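\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,bbm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{knowntheorem}{Theorem}
\renewcommand{\theknowntheorem}{\Alph{knowntheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\one}{\mathbbm{1}}
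\newcommand{\eps}{\varepsilon}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\tow}{tow}

\title{Sharp sparse regularity and cycle removal lemmas with Schatten norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a Schatten norm bound alone implies a removal lemma for odd cycles in sparse graphs. For odd $3\le \ell\le L$, graphs with bounded normalized Schatten $q$-norm and few $L$-cycles are always close to being $\ell$-cycle-free if and only if $q\le L-\ell+2$. This shows exactly how much of Pascadi's removal lemma survives without its dense pairs condition. In the multipartite version, we obtain the full conclusion while imposing that condition on only two consecutive pairs of parts. We also find the optimal entropy bound in Pascadi's regularity lemma. As an application, for $r\ge3$ and $k\ge2$, an $r$-uniform hypergraph of girth greater than $2k+1$ has $O(n^{1+1/k}(\log n)^{-c_k})$ edges, with $c_k>0$.
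\end{abstract}

\maketitle

\section{Introduction}

The model for all the results in this paper is the following theorem of Ruzsa and Szemer\'edi \cite{RS}, which we state with the bound of Fox \cite{Fox}. We write $\tow(x)$ for a tower of twos of height $\lceil x\rceil$.

\begin{knowntheorem}[Triangle removal]\label{thm:dense}
Let $\eps\in(0,1/2)$. If one has to delete $\eps n^2$ edges from an $n$-vertex graph to destroy all its triangles, then it has at least $n^3/\tow(O(\log(1/\eps)))$ triangles.
\end{knowntheorem}

For graphs of density $p=o(1)$, the rescaled statement is false without further hypotheses. Conlon, Fox, Sudakov and Zhao \cite{CFSZ,CFSZ2} showed that for cycles of length at least five, it suffices to assume that there are few $4$-cycles. Pascadi \cite{Pascadi} then developed a more general method based on the \emph{Schatten norms} $\|f\|_{S^q}$, the $\ell^q$ norms of the singular values of the integral operator with kernel $f$. These generalize counts of even cycles: for an $n$-vertex graph $G$ and an integer $k\ge2$,
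\begin{equation}\label{eq:hom}
 \Hom(C_{2k},G)=p^{2k}n^{2k}\,\|\one_G/p\|_{S^{2k}}^{2k}.
\end{equation}
The two main results of \cite{Pascadi} are:
\begin{itemize}
\item[1.] A \emph{regularity lemma}, which approximates $f$ using partitions of bounded entropy;
\item[2.] A \emph{cycle removal lemma}, which assumes a Schatten norm bound and also a \emph{dense pairs condition}. The latter is used to transfer the problem to a dense graph.
\end{itemize}
We find the optimal bound in the first result, and the exact range in which the dense pairs condition can be deleted from the second (Theorem \ref{thm:main}, our main result). This condition is not known to hold in graphs of large girth, so avoiding it leads to new extremal results.

We begin with regularity. Below, $\HH$ denotes Shannon entropy, and $\E(f\mid\mP\otimes\mQ)$ is obtained by averaging $f$ over products of parts.

\begin{theorem}[Optimal sparse regularity lemma]\label{thm:reg}
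Let $1\le q<r\le\infty$ and $\alpha:=(1/q-1/r)^{-1}$. Given finite probability spaces $X,Y$, a function $f:X\times Y\to\CC$ and $\eps\in(0,1)$, there are partitions $\mP$ of $X$ and $\mQ$ of $Y$ with $\HH(\mP),\HH(\mQ)\ll(4/\eps)^{\alpha}$ and
\begin{equation}\label{eq:reg}
 \|f-\E(f\mid\mP\otimes\mQ)\|_{S^r}\le\eps\|f\|_{S^q}.
\end{equation}
The implied constant is absolute. Conversely, if $\eps$ is small enough in terms of $q$ and $r$, there is a nonnegative $f$ for which \eqref{eq:reg} forces $\HH(\mP),\HH(\mQ)\ge\frac1{16}(12\eps)^{-\alpha}$.
\end{theorem}

\begin{remark}
The exponent in \cite[Theorem 3.3]{Pascadi} is $\alpha\cdot2^{\max(\lceil\log_2q\rceil,1)}/q$, which exceeds $\alpha$ unless $q\in\{2,4,8,\dots\}$. Both results extend the weak regularity lemma of Frieze and Kannan \cite{FK}.
\end{remark}

\subsection{Results about graphs}
We write $\Hom(H,G)$ and $\Inj(H,G)$ for the numbers of homomorphisms and of injective homomorphisms from $H$ to $G$. Pascadi's removal lemma reads as follows.

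\begin{knowntheorem}[{\cite[Theorem 1.3]{Pascadi}}]\label{thm:pascadi}
Given an integer $k\ge2$ and $\eps,K,C>0$, one can find $n_0,\delta,\tau>0$ with the following property. Suppose that $p>0$, that $G$ has $n\ge n_0$ vertices, and that
\begin{itemize}
\item[$(a)$] $\|\one_G/p\|_{S^{2k}}\le C$ and $\Inj(C_{2k+1},G)\le\delta p^{2k+1}n^{2k+1}$;
\item[$(b)$] whenever $V(G)$ is split into parts of size at least $\tau n$, the pairs of distinct parts with edge density at least $Kp$ carry at most $\eps pn^2/8$ edges altogether.
\end{itemize}
Then deleting at most $\eps pn^2$ edges makes $G$ free of $C_3,C_5,\dots,C_{2k+1}$.
\end{knowntheorem}

Hypothesis $(b)$ is the dense pairs condition, which originates in \cite{CFSZ}. Zhang \cite{Zhang} recently gave another proof of Theorem \ref{thm:pascadi}, under a more restrictive form of $(b)$. Our main theorem has no hypothesis of this kind.

\begin{theorem}[Sharp removal lemma for odd cycles]\label{thm:main}
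Let $3\le\ell\le L$ be odd and $q\in[1,\infty]$.
\begin{itemize}
\item[$(i)$.] Suppose that $q\le L-\ell+2$. For $\eps\in(0,1/2)$ and $C\ge1$, there are $n_0,\delta>0$ such that for all $n\ge n_0$ and $p>0$, every $n$-vertex graph $G$ with
\[
 \|\one_G/p\|_{S^q}\le C\qquad\text{and}\qquad\Inj(C_L,G)\le\delta p^Ln^L
\]
can be made $\{C_3,C_5,\dots,C_\ell\}$-free by deleting at most $\eps pn^2$ edges. One can take $n_0,\delta^{-1}\le\tow(O_L(\log(C/\eps)))$, and even $n_0,\delta^{-1}\le(C/\eps)^{O_L(1)}$ if $q\le L-\ell$.
\item[$(ii)$.] Suppose that $q>L-\ell+2$. There is a sequence of graphs $G$ on $n\to\infty$ vertices, with parameters $p>0$, such that
\[
 \|\one_G/p\|_{S^q}=O(1)\qquad\text{and}\qquad\Hom(C_L,G)=o(p^Ln^L),
\]
but $G$ contains at least $pn^2/(2\ell^2)$ edge-disjoint $\ell$-cycles. If $q<L$, one can take $p\asymp n^{2/q-1}$.
\end{itemize}
\end{theorem}

\begin{remark}
Take $L=2k+1$ and $q=2k$. Then hypothesis $(a)$ of Theorem \ref{thm:pascadi} is by itself enough to remove the triangles, and is never enough to remove the $5$-cycles. With a bound on the $S^4$ norm, one can remove all the odd cycles shorter than $C_{2k+1}$, but not $C_{2k+1}$.
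\end{remark}

\begin{remark}
The case $\ell=L=3$, $q=2$, $p=1$ is Theorem \ref{thm:dense}, so improving the tower bound in general would improve the dense theorem. The polynomial bound is a sparse version of a theorem of Gishboliner, Shapira and Wigderson \cite{GSW}.
\end{remark}

Theorem \ref{thm:pascadi} comes from a multipartite statement \cite[Theorem 6.1]{Pascadi}, in which each of the $\ell$ sides of the cycle satisfies a dense pairs condition. We need this for only two sides.

\begin{theorem}[Cycle removal with two dense pairs conditions]\label{thm:partite}
Let $\ell\ge3$, $q_1,\dots,q_\ell\in[1,\infty)$ with $\sum_i1/q_i>1$, $\eps\in(0,1/2)$ and $C,K\ge1$. There are $\delta,\tau\ge1/\tow(O_{q_1,\dots,q_\ell}(\log(CK/\eps)))$ with the following property. For $i\in\Z/\ell\Z$, let $X_i$ be a finite probability space, and let $f_i:X_i\times X_{i+1}\to[0,\infty)$ have $\|f_i\|_{S^{q_i}}\le C$. Assume that
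\begin{equation}\label{eq:dense-pairs}
 \E\big[f_i\one_{\E(f_i\mid\mP\otimes\mQ)>K}\big]\le\eps/4\qquad\text{for }i\in\{1,2\},
\end{equation}
whenever $\mP,\mQ$ are partitions of $X_i,X_{i+1}$ into parts of probability at least $\tau$. If $\E\prod_if_i(x_i,x_{i+1})\le\delta$, then there are sets $E_i\subset X_i\times X_{i+1}$ with $\E[f_i\one_{E_i^c}]\le\eps$, such that no tuple $(x_1,\dots,x_\ell)$ has $(x_i,x_{i+1})\in E_i$ for all $i$.
\end{theorem}

Both removal lemmas rest on a counting lemma (Proposition \ref{prop:count}), which finds many cycles from a large fractional packing of cycles that is bounded on two consecutive sides. In Theorem \ref{thm:main}, no side is bounded to begin with. We create two bounded sides by moving one vertex of each packed cycle along a random walk of $k-1$ steps. The two edges at this vertex turn into walks of length $k$, whose endpoints have an $L^2$ density when the $S^{2k}$ norm is bounded. The resulting closed walks have length $L=\ell+2k-2$, which explains the threshold $q=2k=L-\ell+2$.

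\subsection{Corollaries in extremal combinatorics}
Here all cycle lengths are fixed and $n\to\infty$.

\begin{corollary}[Graphs with few even cycles]\label{cor:even}
Let $k\ge2$, and let $L>2k$ be odd. An $n$-vertex graph with $O(n^2)$ copies of $C_{2k}$ and $o(n^{L/k})$ copies of $C_L$ can be made $\{C_3,C_5,\dots,C_{L-2k+2}\}$-free by deleting $o(n^{1+1/k})$ edges. One cannot add $C_{L-2k+4}$ to this list.
\end{corollary}

For comparison, \cite[Theorem 1.2]{CFSZ} removes $C_3$ and $C_5$ from graphs with $o(n^2)$ copies of $C_4$ and $o(n^{5/2})$ copies of $C_5$. So in that theorem, $o(n^2)$ can be relaxed to $O(n^2)$ for removing triangles, but not for removing $5$-cycles. The next result makes no assumption on even cycles.

\begin{corollary}[Graphs with very few $L$-cycles]\label{cor:odd}
Let $3\le\ell<L$ be odd and $k:=(L-\ell+2)/2$. An $n$-vertex graph with $O(n^2)$ copies of $C_L$ can be made $C_\ell$-free by deleting $o(n^{1+1/k})$ edges.
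\end{corollary}

The case $(\ell,L)=(3,5)$, with $o(n^2)$ in place of $O(n^2)$, is \cite[Corollary 1.3]{CFSZ}.

A \emph{Berge cycle} of length $g\ge2$ in a hypergraph consists of distinct vertices $v_i$ and distinct edges $e_i\supset\{v_i,v_{i+1}\}$, for $i\in\Z/g\Z$. The \emph{girth} is the least length of such a cycle.

\begin{corollary}[Hypergraphs of large girth]\label{cor:girth}
For each $k\ge2$ there is $c_k>0$ such that for $r\ge3$, every $r$-uniform hypergraph on $n$ vertices with girth greater than $2k+1$ has $O_k(n^{1+1/k}(\log n)^{-c_k})$ edges.
\end{corollary}

\begin{remark}
The bound $O(n^{1+1/k})$ is classical (see, e.g., \cite{GL}), and $o(n^{1+1/k})$ was proved for $k=1$ in \cite{RS} and for $k=2$ in \cite{CFSZ}. As far as we know, even $o(n^{1+1/k})$ is new for every $k\ge3$. The case $k=3$ is raised at the end of Conlon's survey \cite{Conlon}.
\end{remark}

Conlon suggests reaching the case $k=3$ through the following problem: show that a $C_6$-free graph with $o(n^{7/3})$ copies of $C_7$ can be made $C_7$-free by deleting $o(n^{4/3})$ edges. We do not solve this problem, but we can remove all the shorter odd cycles.

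\begin{corollary}[$C_6$-free graphs]\label{cor:hexagon}
Let $L\ge7$ be odd. An $n$-vertex $C_6$-free graph with $o(n^{L/3})$ copies of $C_L$ can be made $\{C_3,C_5,\dots,C_{L-2}\}$-free by deleting $o(n^{4/3})$ edges.
\end{corollary}

Theorem \ref{thm:reg} is proved in Section \ref{sec:reg}, and the counting lemma in Section \ref{sec:count}. Theorems \ref{thm:main}$(i)$, \ref{thm:partite} and \ref{thm:main}$(ii)$ are proved in Sections \ref{sec:free}, \ref{sec:transfer} and \ref{sec:examples} respectively, and the corollaries in Section \ref{sec:apps}.

\section{Notation and preliminaries}

\subsection{Asymptotic notation}
The notations $a\ll b$ and $a=O(b)$ are synonymous, and logarithms are natural. From Section \ref{sec:count} onwards, implied constants may depend on the cycle lengths and Schatten exponents.

\subsection{Probability spaces, partitions and entropy}
Outside Section \ref{sec:examples}, probability spaces are finite and have no null points. Vertex sets carry the uniform measure, and products carry the product measure. The entropy $\HH(\mP):=\sum_{P\in\mP}\PP(P)\log(1/\PP(P))$ of a partition is subadditive under the common refinement $\mP\vee\mQ$. If $R$ is the union of the parts of $\mP$ with probability less than $\tau<1$, then the definition gives
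\begin{equation}\label{eq:small}
 \PP(R)\le\HH(\mP)/\log(1/\tau).
\end{equation}
We also need Pinsker's inequality: if $u,u'\ge0$ have mean $1$, then
\begin{equation}\label{eq:pinsker}
 \E[u\log(u/u')]\ge\tfrac12\|u-u'\|_{L^1}^2.
\end{equation}

\subsection{Schatten norms}
A function $f:X\times Y\to\CC$ defines an operator $F:L^2(Y)\to L^2(X)$ by $(Fg)(x):=\E_yf(x,y)g(y)$. We always denote this operator by the corresponding capital letter, and $\|f\|_{S^q}=\|F\|_{S^q}$ is the $\ell^q$ norm of its singular values. If $f=\one_G/p$, then $F$ is the adjacency matrix of $G$ divided by $pn$. We write $A_\mP$ for the orthogonal projection $g\mapsto\E(g\mid\mP)$, so that $\E(f\mid\mP\otimes\mQ)$ has operator $A_\mP FA_\mQ$.

The following facts are standard (see \cite[\S2.3]{Pascadi}). The norm $\|F\|_{S^q}$ is nonincreasing in $q$, and does not grow when $F$ is multiplied by an orthogonal projection. One has $\|f\|_{S^2}=\|f\|_{L^2}$, and $\|F\|_{S^r}\le\|F\|_{S^q}^{q/r}\|F\|_{S^\infty}^{1-q/r}$ for $q<r$. Moreover, $\E\prod_{i\in\Z/\ell\Z}f_i(x_i,x_{i+1})=\Tr(F_1\cdots F_\ell)$, and
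\begin{equation}\label{eq:holder}
 |\Tr(F_1\cdots F_\ell)|\le\prod_i\|F_i\|_{S^{r_i}}\qquad\text{if }\sum_i\frac1{r_i}\ge1.
\end{equation}
Finally, for $f\ge0$ and $R\subset X$,
\begin{equation}\label{eq:touch}
 \E[f(x,y)\one_R(x)]\le\|f\|_{S^\infty}\PP(R)^{1/2}.
\end{equation}

\subsection{Packings}
\begin{definition}
Let $\ell\ge3$ and $f_i:X_i\times X_{i+1}\to[0,\infty)$ for $i\in\Z/\ell\Z$. Given $\lambda:X_1\times\dots\times X_\ell\to[0,\infty)$, its \emph{marginal} $\lambda_i(x_i,x_{i+1})$ is the average of $\lambda$ over the other variables. We call $\lambda$ a \emph{packing} in $(f_1,\dots,f_\ell)$ if $\lambda_i\le f_i$ for all $i$. Its \emph{mass} is $\E\lambda$.
\end{definition}

For example, $m$ edge-disjoint $\ell$-cycles in $G$ give a packing of mass $m/(pn^2)$ in $(\one_G/p,\dots,\one_G/p)$. To \emph{discard} some tuples is to set $\lambda=0$ on them. Discarding those with $(x_i,x_{i+1})\in E$ costs at most $\E[f_i\one_E]$ in mass. Averaging a packing over the parts of $\mP_1\otimes\dots\otimes\mP_\ell$ gives a packing of the same mass in the functions $\E(f_i\mid\mP_i\otimes\mP_{i+1})$.

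\begin{lemma}[Packing or removal]\label{lem:packing}
If every packing in $(f_1,\dots,f_\ell)$ has mass at most $\eps$, then there are sets $E_i\subset X_i\times X_{i+1}$ with $\E[f_i\one_{E_i^c}]\le\eps$, such that no tuple has $(x_i,x_{i+1})\in E_i$ for all $i$.
\end{lemma}

\begin{proof}
By compactness there is a packing $\lambda$ of maximal mass. Let $E_i:=\{\lambda_i<f_i\}$, so that $\E[f_i\one_{E_i^c}]\le\E\lambda_i\le\eps$. If some tuple had all its pairs in the sets $E_i$, we could increase $\lambda$ at that tuple.
\end{proof}

\section{The regularity lemma}\label{sec:reg}

As in \cite{Pascadi}, each refinement uses the level sets of a rounded $L^2$ function, and so costs $O(1)$ entropy. The gain comes from using a log-determinant as the energy.

\begin{theorem}[Regularity in terms of singular values]\label{thm:spectral}
Let $f:X\times Y\to\CC$ have singular values $\sigma_i$, and let $t>0$. There is a partition $\mP$ of $X$ with
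\[
 \HH(\mP)\ll\sum_{\sigma_i>t}\log\frac{2\sigma_i}{t}\qquad\text{and}\qquad\|(I-A_\mP)F\|_{S^\infty}\le2t.
\]
\end{theorem}

\begin{proof}
Let $F_0$ consist of the terms with $\sigma_i>t$ in the singular value decomposition of $F$, so that $\|F-F_0\|_{S^\infty}\le t$. Put
\[
 M_\mP:=F_0^*(I-A_\mP)F_0,\qquad\Psi(\mP):=\log\det(I+t^{-2}M_\mP).
\]
Since $0\preceq M_\mP\preceq F_0^*F_0$, we have $0\le\Psi(\mP)\le2\sum_{\sigma_i>t}\log(2\sigma_i/t)$. We claim that if $\sigma:=\|(I-A_\mP)F_0\|_{S^\infty}>t$, then $\mP$ has a refinement $\mP'$ with
\[
 \HH(\mP')\le\HH(\mP)+O(1)\qquad\text{and}\qquad\Psi(\mP')\le\Psi(\mP)-7/16.
\]
The theorem follows by iterating this, starting from the trivial partition.

Choose unit vectors $v,g$ with $(I-A_\mP)F_0v=\sigma g$ and $M_\mP v=\sigma^2v$. Let $Z(x)$ be a Gaussian integer nearest to $2g(x)$, and let $\mQ$ be the partition into level sets of $Z$. Gibbs' inequality gives
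\[
 \HH(\mQ)\le\E|Z|^2+\log\sum_{z\in\Z[i]}e^{-|z|^2}\ll1.
\]
Set $\mP':=\mP\vee\mQ$. As $Z$ is $\mP'$-measurable and $|g-Z/2|^2\le1/8$,
\[
 \langle v,M_{\mP'}v\rangle=\sigma^2\|(I-A_{\mP'})g\|_{L^2}^2\le\sigma^2/8.
\]
By the concavity of $\log\det$,
\[
 \Psi(\mP)-\Psi(\mP')\ge\Tr\big((t^2I+M_\mP)^{-1}(M_\mP-M_{\mP'})\big)\ge\frac{7\sigma^2/8}{t^2+\sigma^2}\ge\frac7{16}.
\]
Here we evaluated the trace in an eigenbasis of $M_\mP$ containing $v$; all its terms are nonnegative, since $M_{\mP'}\preceq M_\mP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
We may assume that $f\ne0$. Apply Theorem \ref{thm:spectral} with $t:=\frac12\eps^{\alpha/q}\|f\|_{S^q}$. Using $\log(2x)\le x^q$ for $x\ge1$, and interpolating between $S^q$ and $S^\infty$, we get
\begin{equation}\label{eq:one-sided}
 \HH(\mP)\ll2^q\eps^{-\alpha}\le(2/\eps)^\alpha,\qquad\|(I-A_\mP)F\|_{S^r}\le\|f\|_{S^q}^{q/r}(2t)^{1-q/r}=\eps\|f\|_{S^q}.
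\end{equation}
The upper bound follows by applying this to $F$ and $F^*$ with $\eps/2$ in place of $\eps$, since $F-A_\mP FA_\mQ=(I-A_\mP)F+A_\mP F(I-A_\mQ)$.

For the lower bound, let $d:=\lfloor(12\eps)^{-\alpha}\rfloor$ and $\theta:=d^{-1/q}$, where $\eps$ is small enough that $\theta\le1/4$. On $X=Y=\{\pm1\}^d$ with the uniform measure, take
\[
 f(x,y):=\prod_{i=1}^d(1+\theta x_iy_i).
\]
A character of degree $a$ is an eigenfunction with eigenvalue $\theta^a$, so $\|f\|_{S^q}^q=(1+1/d)^d\le e$. Write $F=J+\theta\Lambda+F'$, where $J$ and $\Lambda$ project onto the characters of degrees $0$ and $1$, and $\|F'\|_{S^\infty}\le\theta^2$.

Suppose that $\HH(\mP)\le d/8$. For $P\in\mP$, the subadditivity of entropy over coordinates and \eqref{eq:pinsker} give $\log(1/\PP(P))\ge\frac12\sum_i\E[x_i\mid P]^2$. Averaging over $P$ yields $\|A_\mP\Lambda\|_{S^2}^2\le2\HH(\mP)\le d/4$, and hence $|\Tr(\Lambda A_\mP\Lambda A_\mQ)|\le d/2$ for any $\mQ$. Since $A_\mP JA_\mQ=J$,
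\[
 \Tr\big(\Lambda(F-A_\mP FA_\mQ)\big)\ge\theta d-\theta d/2-\theta^2d\ge\theta d/4.
\]
By \eqref{eq:holder}, $\|F-A_\mP FA_\mQ\|_{S^r}\ge\frac14\theta d^{1/r}=\frac14d^{-1/\alpha}\ge3\eps>\eps\|f\|_{S^q}$. Thus \eqref{eq:reg} forces $\HH(\mP)>d/8$, and by symmetry $\HH(\mQ)>d/8$.
\end{proof}

\section{The counting lemma}\label{sec:count}

In Lemma \ref{lem:average} and Proposition \ref{prop:count}, we assume that $\ell\ge3$, $C\ge1$, $q_i\in[1,\infty)$, and
\begin{equation}\label{eq:setup}
 f_i:X_i\times X_{i+1}\to[0,\infty),\qquad\|f_i\|_{S^{q_i}}\le C\quad(i\in\Z/\ell\Z),\qquad\kappa:=\sum_i\frac1{q_i}>1.
\end{equation}
The first lemma is a variant of \cite[Proposition 4.4]{Pascadi}.

\begin{lemma}[Averaging preserves cycle counts]\label{lem:average}
For $\eta\in(0,1)$, there are partitions $\mP_i$ of $X_i$ with $\HH(\mP_i)\le(2C/\eta)^{O(1)}$ such that, whenever $\mQ_i$ refines $\mP_i$ for each $i$,
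\[
 |\Tr(F_1\cdots F_\ell)-\Tr(A_{\mQ_1}F_1\cdots A_{\mQ_\ell}F_\ell)|\le\eta.
\]
\end{lemma}

\begin{proof}
Let $r_i:=\kappa q_i$. By \eqref{eq:one-sided}, we can arrange that $\|(I-A_{\mP_i})F_i\|_{S^{r_i}}\le\eta/(\ell C^{\ell-1})$. The same bound holds for $\mQ_i$, since $I-A_{\mQ_i}=(I-A_{\mQ_i})(I-A_{\mP_i})$. Now insert the projections one at a time and use \eqref{eq:holder}.
\end{proof}

Next is a form of the Blakley--Roy inequality \cite{BR}, with the usual entropy proof (cf.\ \cite{KR}). It requires no upper bound on the functions involved.

\begin{lemma}[Counting paths]\label{lem:path}
Let $\sigma:Y_0\times\dots\times Y_m\to[0,\infty)$, and let $\sigma_i$ be its marginal on $Y_{i-1}\times Y_i$. Then $\E\prod_{i=1}^m\sigma_i(y_{i-1},y_i)\ge(\E\sigma)^m$.
\end{lemma}

\begin{proof}
By homogeneity, assume that $\E\sigma=1$. Let $d_i$ be the marginal of $\sigma$ on $Y_i$. The function $\rho:=\prod_i\sigma_i/\prod_{0<i<m}d_i$, with $0/0:=0$, is the density of a Markov chain, and its marginal on $Y_i$ is also $d_i$. By Jensen's inequality,
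\[
 \E\prod_i\sigma_i=\E\Big[\rho\prod_{0<i<m}d_i\Big]\ge\exp\Big(\sum_{0<i<m}\E[d_i\log d_i]\Big)\ge1.\qedhere
\]
\end{proof}

We now prove the counting lemma itself. The use of an $x\log x$ energy to obtain a tower of logarithmic height is due to Fox \cite{Fox}; see \cite{Tao} for the role of Pinsker's inequality in regularity arguments.

\begin{proposition}[Counting with two bounded sides]\label{prop:count}
Let $\eps\in(0,1/2)$ and $K\ge1$. If $(f_1,\dots,f_\ell)$ has a packing $\lambda$ of mass at least $\eps$ with $\lambda_1,\lambda_2\le K$, then
\[
 \Tr(F_1\cdots F_\ell)\ge1/\tow(O(\log(CK/\eps))).
\]
\end{proposition}

\begin{proof}
Put $\pi:=\lambda/\E\lambda$ and $B:=K/\eps$. Then $\pi$ is a probability density with $\eps\pi_i\le f_i$ for all $i$, and $\pi_1,\pi_2\le B$.

\emph{Step 1: a chain of partitions of $X_2$.} Let $\mR_0:=\{X_2\}$ and $H_0:=1$. Given $\mR_s$ and $H_s\ge\HH(\mR_s)$, set
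\[
 \tau_s:=e^{-10BH_s},\qquad\eta_s:=\eps^\ell(\tau_s/2)^{\ell-1}/3200.
\]
Let $\mR_{s+1}$ be the common refinement of $\mR_s$ and the partition of $X_2$ that Lemma \ref{lem:average} gives for $\eta=\eta_s$. Its entropy is at most $H_{s+1}:=H_s+(2C/\eta_s)^{O(1)}$. Using the partitions into singletons on the other spaces, we have
\begin{equation}\label{eq:chain}
 \Tr(F_1\cdots F_\ell)\ge\Tr(F_1A_{\mR_{s+1}}F_2F_3\cdots F_\ell)-\eta_s.
\end{equation}

Let $u_s(x_1,x_2)$ and $w_s(x_2,x_3)$ be obtained from $\pi_1$ and $\pi_2$ by averaging $x_2$ over its part of $\mR_s$. The energy $\Phi_s:=\E[u_s\log u_s]+\E[w_s\log w_s]$ lies in $[0,2\log B]$, and
\[
 \Phi_{s+1}-\Phi_s=\E[u_{s+1}\log(u_{s+1}/u_s)]+\E[w_{s+1}\log(w_{s+1}/w_s)].
\]
This increment is at most $10^{-5}$ for some $s<N:=\lceil2\cdot10^5\log B\rceil$. Fix such an $s$. By \eqref{eq:pinsker},
\begin{equation}\label{eq:stable}
 \|u_{s+1}-u_s\|_{L^1}\le1/160,\qquad\|w_{s+1}-w_s\|_{L^1}\le1/160.
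\end{equation}

\emph{Step 2: large common neighborhoods.} For $P\in\mR_s$, let $U_P$ be the set of $x_1\in X_1$ such that
\[
 u_s(x_1,P)\ge\tfrac1{20}\qquad\text{and}\qquad\E_{y\in P}|u_{s+1}(x_1,y)-u_s(x_1,P)|\le\tfrac18u_s(x_1,P),
\]
where $u_s(x_1,P)$ is the value of $u_s(x_1,\cdot)$ on $P$. Define $W_P\subset X_3$ in the same way from $w_s$ and $w_{s+1}$. If $x_1\in U_P$, Markov's inequality shows that $u_{s+1}(x_1,\cdot)\ge1/40$ on at least three quarters of $P$, by measure. The same holds for $w_{s+1}(\cdot,x_3)$ if $x_3\in W_P$. Hence
\begin{equation}\label{eq:common}
 \E_y[u_{s+1}(x_1,y)w_{s+1}(y,x_3)]\ge\PP(P)/3200\qquad\text{for \emph{all} }(x_1,x_3)\in U_P\times W_P.
\end{equation}

Now sample $(x_1,\dots,x_\ell)$ with density $\pi$, and let $P\in\mR_s$ be the part containing $x_2$. A given pair $(x_1,P)$ occurs with probability $\PP(x_1)\PP(P)u_s(x_1,P)$. So the first condition defining $U_P$ fails with probability at most $1/20$, and by \eqref{eq:stable} the second fails with probability at most $8/160$. Thus $x_1\notin U_P$ with probability at most $1/10$, and likewise for $x_3\notin W_P$. As $x_2$ has density at most $B$, \eqref{eq:small} shows that $\PP(P)<\tau_s$ with probability at most $1/10$. At most $1/\tau_s$ parts have $\PP(P)\ge\tau_s$, so one of these satisfies
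\begin{equation}\label{eq:mass}
 \E[\pi\,\one_{U_P}(x_1)\one_{W_P}(x_3)]\ge\tau_s/2.
\end{equation}

\emph{Step 3: closing the cycles.} Fix this $P$. Average the integrand of \eqref{eq:mass} over $x_2$, and apply Lemma \ref{lem:path} in the variables $x_3,\dots,x_\ell,x_1$. This gives
\[
 \E\Big[\one_{U_P}(x_1)\one_{W_P}(x_3)\prod_{i=3}^\ell\pi_i(x_i,x_{i+1})\Big]\ge(\tau_s/2)^{\ell-2}.
\]
Combining this with \eqref{eq:common} and $f_i\ge\eps\pi_i$, we obtain
\[
 \Tr(F_1A_{\mR_{s+1}}F_2F_3\cdots F_\ell)\ge\eps^\ell\,\E[u_{s+1}w_{s+1}\pi_3\cdots\pi_\ell]\ge\eps^\ell\frac{\tau_s}{3200}\Big(\frac{\tau_s}2\Big)^{\ell-2}=2\eta_s.
\]
By \eqref{eq:chain}, $\Tr(F_1\cdots F_\ell)\ge\eta_s\ge\eta_N$. Finally, $H_{j+1}\le\exp(O(BCH_j))$ for all $j$, and $N\ll\log B$. Therefore $1/\eta_N\le\tow(O(\log(BC)))$.
\end{proof}

To pass from closed walks to cycles we use a spectral estimate, in the spirit of Janzer's bounds for degenerate cycles \cite{Janzer}.

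\begin{lemma}[Repeated vertices]\label{lem:repeat}
Let $G$ be an $n$-vertex graph and $f=\one_G/p$, and let $m_a(v)$ be the $(v,v)$ entry of the matrix $|F|^a$. For $L\ge3$, at most $L^2(pn)^Lm_2(v)m_{L-2}(v)$ homomorphisms $C_L\to G$ take the value $v$ more than once.
\end{lemma}

\begin{proof}
Fix two positions on $C_L$ at distance $a$. The number of homomorphisms sending both to $v$ is $(pn)^L(F^a)_{vv}(F^{L-a})_{vv}$, which vanishes unless $2\le a\le L-2$, as $G$ has no loops. By the spectral theorem, there is a probability measure $\rho_v$ with $(F^a)_{vv}=\int x^a\,d\rho_v$ and $m_a(v)=\int|x|^a\,d\rho_v$ for all $a$. H\"older's inequality now gives $m_a(v)m_{L-a}(v)\le m_2(v)m_{L-2}(v)$.
\end{proof}

\section{Transference-free results}\label{sec:free}

We first prove a weighted form of Theorem \ref{thm:main}$(i)$. Part $(ii)$ below adapts the argument of \cite{GSW}, with neighborhoods replaced by $k$-step neighborhoods.

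\begin{proposition}[Long cycles from a packing of short ones]\label{prop:walk}
Let $k\ge1$, $\ell\ge3$, $\eps\in(0,1/2)$ and $C\ge1$. Let $f:X\times X\to[0,\infty)$ be symmetric with $\|f\|_{S^{2k}}\le C$, and suppose that the $\ell$-tuple $(f,\dots,f)$ has a packing of mass at least $\eps$. Then
\begin{itemize}
\item[$(i)$.] $\Tr(F^{\ell+2k-2})\ge1/\tow(O(\log(C/\eps)))$;
\item[$(ii)$.] $\Tr(F^{\ell+2k})\ge(\eps/C)^{O(1)}$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\theta:=\eps/(4\ell)$. Starting with $U=X$, repeatedly delete from $U$ a point $x$ whose degree $d(x):=\E_y[f(x,y)\one_U(y)]$ into the current set is less than $\theta$. At the end, $d\ge\theta$ on $U$ and $\E[f\one_{(U\times U)^c}]\le2\theta$. Discarding the tuples outside $U^\ell$ leaves a packing $\lambda$ of mass at least $\eps/2$. Let $h$ be the kernel of $F^k$. It is symmetric and nonnegative, and
\[
 \|h\|_{L^2}=\|h\|_{S^2}=\|f\|_{S^{2k}}^k\le C^k.
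\]

$(i)$. Consider the random walk on $U$ with transition density $f(x,y)\one_U(y)/d(x)\le f(x,y)/\theta$. Let $W(x,v)$ be its transition density after $k-1$ steps (for $k=1$, the kernel of the identity). Define
\[
 \lambda'(x_1,v,x_3,\dots,x_\ell):=\theta^{k-1}\E_{x_2}[\lambda(x_1,x_2,\dots,x_\ell)W(x_2,v)].
\]
The mass of $\lambda'$ is at least $2\eps'$, where $\eps':=\theta^{k-1}\eps/4$. Its first marginal satisfies
\[
 \lambda'_1(x_1,v)\le\theta^{k-1}\E_{x_2}[f(x_1,x_2)\one_U(x_2)W(x_2,v)]\le h(x_1,v).
\]
In the same way $\lambda_2'\le h$, while $\lambda_i'\le\lambda_i\le f$ for $3\le i\le\ell$. So $\lambda'$ is a packing in $(h,h,f,\dots,f)$.

Let $K:=2C^{2k}/\eps'$, so that $\E[h\one_{h>K}]\le\eps'/2$. Discarding the tuples with $h(x_1,v)>K$ or $h(v,x_3)>K$ leaves a packing of mass at least $\eps'$, whose first two marginals are at most $K$. The claim now follows from Proposition \ref{prop:count}, with exponents $(2,2,2k,\dots,2k)$ and with $C^k$ in place of $C$.

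$(ii)$. Let $K:=(4C^{k+1}/\eps)^2$ and $R:=\{x:\E_vh(x,v)^2>K\}$, so that $\PP(R)\le(\eps/4C)^2$. Discard the tuples with $x_1\in R$; by \eqref{eq:touch}, $\lambda$ still has mass at least $\eps/4$. For $x\in U\setminus R$ we have $\E_vh(x,v)\ge\theta^k$, so Cauchy--Schwarz gives $\PP_v(h(x,v)\ge\theta^k/2)\ge\theta^{2k}/(4K)$. Writing
\[
 N_v:=\{x:h(x,v)\ge\theta^k/2\},\qquad a_v:=\E[\lambda\,\one_{N_v}(x_1)],
\]
we deduce that $\E_va_v\ge\eps\theta^{2k}/(16K)$. Push the measure with density $\lambda\one_{N_v}(x_1)$ forward under $(x_1,\dots,x_\ell)\mapsto(x_1,\dots,x_\ell,x_1)$. Lemma \ref{lem:path}, applied to its density, gives $\langle\one_{N_v},F^\ell\one_{N_v}\rangle\ge a_v^\ell$. Hence
\[
 \Tr(F^{\ell+2k})=\E_v\langle h(\cdot,v),F^\ell h(\cdot,v)\rangle\ge\frac{\theta^{2k}}4\E_va_v^\ell\ge\frac{\theta^{2k}}4\Big(\frac{\eps\theta^{2k}}{16K}\Big)^\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}$(i)$]
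We use part $(ii)$ of Proposition \ref{prop:walk} with $2k=L-\ell$ if $q\le L-\ell$, and part $(i)$ with $2k=L-\ell+2$ otherwise. Let $3\delta$ be the lower bound that it gives for the parameters $\eps/(2\ell)$ and $C$.

Let $f:=\one_G/p$. Since $q\le L-1$, the quantities in Lemma \ref{lem:repeat} satisfy $\sum_vm_{L-1}(v)=\|f\|_{S^{L-1}}^{L-1}\le C^{L-1}$. Put
\[
 \eta:=\big(\delta/(L^2C^{L-1})\big)^{L-1},\qquad R:=\{v:m_{L-1}(v)>\eta\},\qquad n_0:=4C^{L+1}/(\eps^2\eta).
\]
Then $|R|\le C^{L-1}/\eta$, so by \eqref{eq:touch} at most $\eps pn^2/2$ edges meet $R$ when $n\ge n_0$. Delete these edges to obtain $G'$, and note that $f':=\one_{G'}/p$ has $\|f'\|_{S^{2k}}\le C$. By H\"older's inequality, $m_2(v)m_{L-2}(v)\le m_{L-1}(v)^{L/(L-1)}$. Lemma \ref{lem:repeat} therefore gives
\[
 \Tr((F')^L)=\frac{\Hom(C_L,G')}{(pn)^L}\le\frac{\Inj(C_L,G)}{(pn)^L}+L^2\eta^{1/(L-1)}\sum_{v\notin R}m_{L-1}(v)\le2\delta.
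\]
By the choice of $\delta$, every packing in the $\ell$-tuple $(f',\dots,f')$ has mass less than $\eps/(2\ell)$. Take the sets $E_i$ from Lemma \ref{lem:packing}, and delete each edge $\{x,y\}$ of $G'$ for which $(x,y)$ or $(y,x)$ lies outside some $E_i$. This deletes at most $\eps pn^2/2$ further edges. The remaining graph has no closed walk of length $\ell$, and so no odd cycle of length at most $\ell$.
\end{proof}

\section{The transference step}\label{sec:transfer}

We follow the transference in \cite[\S6]{Pascadi}, including its treatment of small parts. Proposition \ref{prop:count} replaces the dense removal lemma, so only two sides need bounded models.

\begin{proof}[Proof of Theorem \ref{thm:partite}]
Let $3\delta$ be the lower bound in Proposition \ref{prop:count} for the parameters $\eps/4$, $C$ and $4K$. Take the partitions $\mP_i$ from Lemma \ref{lem:average} with $\eta=\delta$, and put $g_i:=\E(f_i\mid\mP_i\otimes\mP_{i+1})$. Then $\|g_i\|_{S^{q_i}}\le C$ and
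\begin{equation}\label{eq:few}
 \E\prod_ig_i(x_i,x_{i+1})\le2\delta.
\end{equation}

Let $R_i$ be the union of the parts of $\mP_i$ with probability less than $\tau$. By \eqref{eq:small}, we can choose $\tau$ of the stated size so that $\PP(R_i)\le(\eps/12C)^2$. Define a coarser partition $\mP_i'$ as follows. If $\PP(R_i)\ge\tau$, make $R_i$ a single part; otherwise, merge it with one of the other parts. All parts of $\mP_i'$ have probability at least $\tau$, and each part of $\mP_i$ outside $R_i$ lies in a part of $\mP_i'$ of at most twice its probability. Therefore
\begin{equation}\label{eq:compare}
 g_i\le4g_i'\quad\text{on }R_i^c\times R_{i+1}^c,\qquad\text{where }g_i':=\E(f_i\mid\mP_i'\otimes\mP_{i+1}').
\end{equation}

If the conclusion fails, Lemma \ref{lem:packing} gives a packing in $(f_1,\dots,f_\ell)$ of mass greater than $\eps$. Discard the tuples with $x_i\in R_i$ for some $i\in\{1,2,3\}$, which costs at most $\eps/4$ by \eqref{eq:touch}. Then discard those with $g_i'(x_i,x_{i+1})>K$ for some $i\in\{1,2\}$, which costs at most $\eps/2$ by \eqref{eq:dense-pairs}. The discarded set is a union of parts of $\mP_1\otimes\dots\otimes\mP_\ell$. Averaging over these parts thus gives a packing in $(g_1,\dots,g_\ell)$ of mass at least $\eps/4$, whose first two marginals are at most $4K$ by \eqref{eq:compare}. Proposition \ref{prop:count} now contradicts \eqref{eq:few}.
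\end{proof}

\section{Counterexamples above the threshold}\label{sec:examples}

In this section we prove Theorem \ref{thm:main}$(ii)$. Put $k:=(L-\ell+2)/2$. Since $2k<L$ and Schatten norms are nonincreasing, we may assume that $2k<q<L$. Choose an integer $N\ge1$ with $q>2k+2/N$, and let
\[
 m:=(k-1)N+1,\qquad\gamma(t):=(t,tt^T)\quad\text{for }t\in\R^{m\times N}.
\]
Thus $\gamma(t)$ consists of an $m\times N$ matrix and a symmetric $m\times m$ matrix. We identify the space of such pairs, with the trace inner product, with $\R^D$. Fix a smooth probability density $\psi$ on $\R^{m\times N}$, supported where $|\gamma(t)|<1/(4\ell L)$, and let $\mu$ be the image of $\psi(t)\,dt$ under $\gamma$. We write $e(x):=e^{2\pi ix}$, $\hat\mu(\xi):=\int e(-\xi\cdot x)\,d\mu(x)$ and $\T:=\R/\Z$. Implied constants may now depend on $N$ and $\psi$.

\begin{remark}
When $k=1$, $\gamma$ parametrizes a paraboloid, and the obstruction below is the convexity used by Behrend \cite{Behrend}. Measures with Fourier decay that avoid the equations arising for $k=1$ were also built by Shmerkin \cite{Shmerkin} and by Liang and Pramanik \cite{LP}. For $N=1$, the exponent in the next lemma goes back to Mockenhaupt \cite{Mock}. Taking $N$ large is what lets us approach $2k$.
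\end{remark}

\begin{lemma}[Fourier decay]\label{lem:decay}
One has $\sum_{\xi\in\Z^D}|\hat\mu(\xi)|^q<\infty$.
\end{lemma}

\begin{proof}
For $b\in\R^{m\times N}$ and a symmetric matrix $A$ with eigenvalues $\omega_1,\dots,\omega_m$, we have $\hat\mu(b,A)=\int\psi(t)e(-\langle b,t\rangle-\langle At,t\rangle)\,dt$. Squaring and integrating by parts,
\[
 |\hat\mu(b,A)|^2\le\int_{|h|\le1}\Big|\int\psi(t+h)\psi(t)e(-2\langle Ah,t\rangle)\,dt\Big|\,dh\ll\int_{|h|\le1}\frac{dh}{(1+|Ah|^2)^{mN}}.
\]
After diagonalizing $A$, the last integrand is at most $\prod_{i,j}(1+\omega_i^2h_{ij}^2)^{-1}$. It follows that $|\hat\mu(b,A)|\ll\prod_i(1+\omega_i^2)^{-N/4}$. Also, $\int|\hat\mu(b,A)|^2\,db=\int\psi^2$ by Plancherel's theorem. We now use Weyl's integration formula for symmetric matrices, whose Jacobian is $\prod_{i<j}|\omega_i-\omega_j|\le\prod_i(1+\omega_i^2)^{(m-1)/2}$. This gives
\[
 \int_{\R^D}|\hat\mu|^q\ll\Big(\int_\R(1+\omega^2)^{-N(q-2)/4+(m-1)/2}\,d\omega\Big)^m,
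\]
which is finite because $N(q-2)>2m$.

Finally, let $\chi$ be a smooth compactly supported function equal to $1$ on the support of $\mu$. Then $\hat\mu=\hat\chi*\hat\mu$, so $|\hat\mu|^q\ll|\hat\chi|*|\hat\mu|^q$ by H\"older's inequality. Sum this over $\Z^D$, using the rapid decay of $\hat\chi$.
\end{proof}

Call a vector $c=(c_1,\dots,c_L)$ of nonzero integers \emph{admissible} if $|c_i|<\ell$ for all $i$, $\sum_ic_i=0$, some entry equals $1$, and at most $k$ entries are negative.

\begin{lemma}[Vanishing counts]\label{lem:vanish}
If $c$ is admissible, then $\sum_{\xi\in\Z^D}\prod_i\hat\mu(c_i\xi)$ converges absolutely to $0$.
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $\sum_ic_i\gamma(t_i)$, where the $t_i$ are independent with density $\psi$. It is supported on a compact set of such sums, inside the ball of radius $1/4$, so we may view it on $\T^D$. Its Fourier coefficients $\prod_i\hat\mu(c_i\xi)$ are absolutely summable, by Lemma \ref{lem:decay}, H\"older's inequality and $L>q$. Hence $\nu$ has a continuous density, and the series in question is the value of this density at $0$. It thus suffices to show that $\sum_ic_i\gamma(t_i)\ne(0,-zI)$ for all matrices $t_i$ and all $z>0$.

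Suppose that equality holds, and order the terms so that $c_1<0$. Since $\sum_ic_i=0$ and $\sum_ic_it_i=0$,
\[
 \sum_ic_i(t_i-t_1)(t_i-t_1)^T=\sum_ic_it_it_i^T=-zI.
\]
The matrices $t_i-t_1$ with $c_i<0$ have at most $(k-1)N<m$ nonzero columns in total. Choose a unit vector $y\in\R^m$ orthogonal to all of them. Then $-z=\sum_{c_i>0}c_i|(t_i-t_1)^Ty|^2\ge0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}$(ii)$]
Fix $\delta>0$. It suffices to find arbitrarily large examples with $\Hom(C_L,G)\ll\delta p^Ln^L$, all implied constants being independent of $\delta$.

Convolve $\mu$ with a smooth nonnegative approximate identity on $\T^D$. By Lemma \ref{lem:vanish} and dominated convergence, we obtain a smooth probability density $\phi$ on $\T^D$ with $|\hat\phi|\le|\hat\mu|$ and $\sum_\xi\prod_i\hat\phi(c_i\xi)\le\delta$ for all admissible $c$.

Let $M>\ell$ be a prime and $\Gamma:=(\Z/M\Z)^D$. Below, $o(1)$ refers to $M\to\infty$ with $\phi$ fixed. For $g:\Gamma\to\R$, put $\hat g(\xi):=\E_sg(s)e(-\xi\cdot s/M)$ and
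\[
 \Lambda_c(g):=\sum_{\xi\in\Gamma}\prod_i\hat g(c_i\xi).
\]
This is the mean of $\prod_ig(s_i)$ over the solutions of $\sum_ic_is_i=0$ in $\Gamma$. Let $\phi_M(s):=\phi(s/M)$. After eliminating a variable with coefficient $1$, $\Lambda_c(\phi_M)$ is a Riemann sum converging to $\sum_\xi\prod_i\hat\phi(c_i\xi)$. Also, $\hat{\phi_M}(\xi)$ is the sum of $\hat\phi$ over the residue class $\xi$, and $\hat\phi$ is absolutely summable. So, with $\|\cdot\|_q$ denoting the $\ell^q$ norm,
\[
 \Lambda_c(\phi_M)\le\delta+o(1),\qquad\|\hat{\phi_M}\|_q\le\|\hat\mu\|_{\ell^q(\Z^D)}+o(1),\qquad\E\phi_M=1+o(1).
\]

Set $p:=|\Gamma|^{2/q-1}$, so that $p\phi_M\le1$ for large $M$. Form $S\subset\Gamma$ by including each $s$ independently with probability $p\phi_M(s)$, and let $g:=\one_S/p$. For $u\in\{q,L\}$, Rosenthal's moment inequality gives
\[
 \E_S\|\hat g-\hat{\phi_M}\|_u^u\ll|\Gamma|\,\frac{(p|\Gamma|)^{u/2}+p|\Gamma|}{(p|\Gamma|)^u}\ll|\Gamma|^{1-u/q}.
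\]
By Markov's inequality, we can fix $S$ with $\|\hat g\|_q\ll1$ and $\|\hat g-\hat{\phi_M}\|_L=o(1)$. Looking at $\xi=0$ gives $|S|\ge p|\Gamma|/2$ for large $M$. Since multiplication by $c_i$ permutes $\Gamma$, H\"older's inequality also gives $\Lambda_c(g)\le2\delta$ for large $M$ and all admissible $c$.

Let $a_1=\dots=a_{\ell-1}:=1$ and $a_\ell:=1-\ell$. Define $G$ on $\Gamma\times\Z/\ell\Z$ by joining $(x,i)$ to $(x+a_is,i+1)$ for all $s\in S$. Then $n=\ell|\Gamma|$ and $p\asymp n^{2/q-1}$. The adjacency matrix is a sum of $2\ell$ blocks, each with singular values $p|\Gamma||\hat g(\xi)|$, so $\|\one_G/p\|_{S^q}\le2\|\hat g\|_q\ll1$. Each pair $(x,s)\in\Gamma\times S$ gives an $\ell$-cycle on the vertices $(x+(i-1)s,i)$, $1\le i\le\ell$. Any edge of this cycle determines $(x,s)$, so we have $|\Gamma||S|\ge pn^2/(2\ell^2)$ edge-disjoint cycles.

It remains to count closed walks of length $L$. Each projects to one of at most $\ell2^L$ closed walks in $\Z/\ell\Z$. Fix such a projection. Its winding number $w$ is odd since $L$ is odd, and after reversing the walk we may assume that $w\ge1$. If it crosses the edge from $i$ to $i+1$ backwards $b_i$ times, then it crosses it forwards $b_i+w$ times, and $L=w\ell+2\sum_ib_i$. Its closed lifts to $G$ correspond to a starting point in $\Gamma$ and a solution in $S$ of an equation $\sum_jc_js_j=0$. Here a forward crossing contributes the coefficient $a_i$, and a backward crossing contributes $-a_i$. The coefficients sum to $w\sum_ia_i=0$, and the number of negative ones is
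\[
 w+\sum_ib_i=w+\frac{L-w\ell}2\le1+\frac{L-\ell}2=k.
\]
So $c$ is admissible, and there are $(p|\Gamma|)^L\Lambda_c(g)\le2\delta p^Ln^L$ closed lifts, as required.
\end{proof}

\section{Applications}\label{sec:apps}

Throughout this section, $k\ge2$ and $p:=n^{1/k-1}$.

\subsection{Graphs with few even cycles}
We use the supersaturation theorem for even cycles (due to Simonovits; see Morris and Saxton \cite{MS}): for $x$ large in terms of $k$, a graph with $N$ vertices and $xN^{1+1/k}$ edges has $\gg x^{2k}N^2$ copies of $C_{2k}$. Equivalently, a graph with at most $N$ vertices and $T$ copies of $C_{2k}$ has
\begin{equation}\label{eq:supersat}
 O(N^{1+1/k}+NT^{1/2k})\quad\text{edges}.
\end{equation}

\begin{lemma}[Cleaning]\label{lem:clean}
Let $\eps\in(0,1/2)$ and $C\ge1$, and let $G$ be an $n$-vertex graph with at most $Cn^2$ copies of $C_{2k}$. By deleting at most $\eps n^{1+1/k}$ edges, one can obtain a graph $G'$ with maximum degree at most $Dn^{1/k}$ and $\|\one_{G'}/p\|_{S^{2k}}\le D$, where $D=(C/\eps)^{O(1)}$.
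\end{lemma}

\begin{proof}
Let $\beta$ be a small constant multiple of $\eps^{2k}/C$. If $\beta n<1$, then $G'=G$ and $D=1/\beta$ work. Otherwise, let $B$ consist of the $\lfloor\beta n\rfloor$ vertices of largest degree. Splitting the other vertices into blocks of size at most $|B|$, we decompose the edges meeting $B$ into $O(1/\beta)$ graphs with at most $2\beta n$ vertices each. By \eqref{eq:supersat} and H\"older's inequality, the number of these edges is
\[
 O\big((\beta^{1/k}+(\beta C)^{1/2k})n^{1+1/k}\big)\le\eps n^{1+1/k}.
\]
Delete them to obtain $G'$. As $G$ has $O(Cn^{1+1/k})$ edges, $G'$ has maximum degree at most $D_0n^{1/k}$, with $D_0\ll C/\beta$.

Let $f:=\one_{G'}/p$ and $z:=\|f\|_{S^{2k}}^{2k}$. In Lemma \ref{lem:repeat} we have $m_2(v)=\deg(v)/(pn)^2\le D_0n^{-1/k}$. H\"older's inequality for the $n$ eigenvalues gives $\sum_vm_{2k-2}(v)\le n^{1/k}z^{1-1/k}$. By \eqref{eq:hom} and Lemma \ref{lem:repeat}, $z\ll C+D_0z^{1-1/k}$, and so $z\ll C+D_0^k$.
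\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:even}]
For the first claim, apply Lemma \ref{lem:clean} and then Theorem \ref{thm:main}$(i)$, with $q=2k$ and $\ell=L-2k+2$. For the second, use \eqref{eq:hom} and Theorem \ref{thm:main}$(ii)$, with $q=2k$ and $\ell=L-2k+4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:odd}]
Deleting a maximal family of edge-disjoint $\ell$-cycles destroys all $\ell$-cycles. So it suffices to rule out, for fixed $\eps>0$ and large $n$, a family of $\eps n^{1+1/k}$ such cycles. We use a standard coloring argument (as in \cite{FO} for $\ell=3$). Color the vertices randomly by $\Z/\ell\Z$. For some coloring, at least an $\ell^{-\ell}$ proportion of the cycles see the colors in cyclic order. Keep only these cycles, and let $G_i$ consist of their edges between colors $i$ and $i+1$.

Given a $2k$-cycle in $G_i$, replace one of its edges by the rest of the kept $\ell$-cycle through that edge. The new vertices have colors other than $i$ and $i+1$. We thus get a cycle of length $2k+\ell-2=L$, from which the $2k$-cycle can be recovered. Hence each $G_i$ has $O(n^2)$ copies of $C_{2k}$.

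Apply Lemma \ref{lem:clean} to each $G_i$, deleting so few edges that half of the kept cycles survive. The union $G'$ of the cleaned graphs has $\|\one_{G'}/p\|_{S^{2k}}=O_\eps(1)$, by the triangle inequality. It has $\gg\eps pn^2$ edge-disjoint $\ell$-cycles, but only $O(n^2)=o(p^Ln^L)$ copies of $C_L$. This contradicts Theorem \ref{thm:main}$(i)$.
\end{proof}

\subsection{Graphs and hypergraphs of large girth}
For graphs of girth greater than $2k$, averaging over large parts improves the Schatten exponent from $2k$ to about $k$. This allows us to go beyond Corollary \ref{cor:even}.

\begin{proposition}[Unions of graphs of large girth]\label{prop:girth}
Let $j:=\lceil k/2\rceil$, and let $\ell,L$ be odd, with $L>2k$ and $3\le\ell\le L-2j+2$. For $\eps\in(0,1/2)$ and $m\ge1$, there are $n_0,\delta>0$ with the following property. Let $G$ be an edge-disjoint union of $m$ graphs of girth greater than $2k$, on the same $n\ge n_0$ vertices. If $G$ has $\eps n^{1+1/k}$ edge-disjoint $\ell$-cycles, then $\Inj(C_L,G)\ge\delta n^{L/k}$. If $\ell\le L-2j$, one can take $\log n_0\le(m/\eps)^{O(1)}$.
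\end{proposition}

\begin{proof}
Call the $m$ graphs $G_i$, and write $f_i:=\one_{G_i}/p$ and $f:=\sum_if_i$. Apply Lemma \ref{lem:clean} to each $G_i$, with $\eps/(2m)$ in place of $\eps$. We may then assume that $G$ has maximum degree at most $\Delta:=Dn^{1/k}$, that $\|f\|_{S^{2k}}\le D$, and that the $\ell$-tuple $(f,\dots,f)$ has a packing of mass at least $\eps/2$. Here $D=(m/\eps)^{O(1)}$.

Let $\mP$ be any partition of the vertices, and let $R$ be the union of its parts of probability less than $n^{-1/k}$. We claim that
\begin{equation}\label{eq:halved}
 \|g\|_{S^{2j}}\le2mD,\qquad\text{where }g:=\E(f\mid\mP\otimes\mP)\one_{R^c\times R^c}.
\end{equation}
The operator of $g$ is $\Pi F\Pi$, where $\Pi$ projects onto the $\mP$-measurable functions vanishing on $R$. Jensen's inequality gives $\langle u,F_iu\rangle^{2j}\le\langle u,F_i^{2j}u\rangle$ for unit vectors $u$. Summing over an orthonormal eigenbasis of $\Pi F_i\Pi$ in the range of $\Pi$, we get
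\[
 \|\Pi F_i\Pi\|_{S^{2j}}^{2j}\le\Tr(\Pi F_i^{2j})=n^{-2j/k}\sum_{P\in\mP,\ P\not\subset R}\frac{w_i(P)}{|P|},
\]
where $w_i(P)$ counts the walks of length $2j$ in $G_i$ with both ends in $P$. By the girth assumption, two given vertices are joined by at most one non-backtracking walk of length $k$, and so by at most $\Delta^{2j-k}$ of length $2j$. At most $2j|P|\Delta^{2j-1}$ walks of length $2j$ start in $P$ and backtrack. Hence
\[
 w_i(P)\le|P|^2\Delta^{2j-k}+2j|P|\Delta^{2j-1}.
\]
There are at most $n^{1/k}$ parts outside $R$, so $\|\Pi F_i\Pi\|_{S^{2j}}^{2j}\le D^{2j-k}+2jD^{2j-1}\le(2D)^{2j}$. The triangle inequality now gives \eqref{eq:halved}.

Let $3\delta$ be the lower bound for closed walks of length $L$ in Proposition \ref{prop:walk}, for the parameters $\eps/4$ and $2mD$. Here we use part $(ii)$ with Schatten exponent $L-\ell$ if this is at least $2j$, and part $(i)$ with exponent $L-\ell+2\ge2j$ otherwise. Note that $\delta$ does not depend on $\mP$. Apply Lemma \ref{lem:average} to $L$ copies of $f$, with exponents $2k$ and $\eta=\delta$, and let $\mP$ be the common refinement of the resulting partitions. By \eqref{eq:small}, $\PP(R)\le(2D/\delta)^{O(1)}/\log n$.

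Suppose that $\log n$ exceeds a sufficiently large fixed power of $D/(\eps\delta)$. By \eqref{eq:touch}, discarding the tuples that meet $R$ costs at most $\eps/4$. Averaging then gives a packing in $(g,\dots,g)$ of mass at least $\eps/4$. Since the kernels are nonnegative,
\[
 \Tr(F^L)\ge\Tr((A_\mP FA_\mP)^L)-\delta\ge\Tr((\Pi F\Pi)^L)-\delta\ge2\delta.
\]
Finally, $L-2\ge2k-1$ and H\"older's inequality give $\sum_vm_{L-2}(v)\le n^{1/2k}D^{L-2}$, while $m_2(v)\le Dn^{-1/k}$. By Lemma \ref{lem:repeat}, the non-injective homomorphisms contribute at most $L^2D^{L-1}n^{-1/2k}\le\delta$ to $\Tr(F^L)$. Therefore $\Inj(C_L,G)\ge\delta n^{L/k}$. If $\ell\le L-2j$, then $\delta\ge(\eps/m)^{O(1)}$, which gives the bound on $n_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:girth}]
Two hyperedges share at most one vertex. Replacing each hyperedge by three of its vertices thus preserves the number of hyperedges, and it does not decrease the girth. Keeping at least $2/9$ of the triples, we may also assume that the hypergraph is $3$-partite. Say that $\eps n^{1+1/k}$ triples remain; deleting more triples if necessary, we may assume that $\eps<1/2$.

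Let $G$ be the union of the edge-disjoint triangles spanned by the triples. A cycle in $G$ of length at most $2k+1$ uses edges from at most $2k+1$ triples. These triples contain no Berge cycle, so their incidence graph is a forest, and the cycle must be one of our triangles. Thus $G$ is $C_{2k+1}$-free, and it is the union of three bipartite graphs of girth greater than $2k$.

Apply Proposition \ref{prop:girth} with $\ell=m=3$ and $L=2k+1$. For $k\ge2$ we have $3\le L-2\lceil k/2\rceil$, so we must have $\log n\le\eps^{-O(1)}$, as claimed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hexagon}]
By a theorem of K\"uhn and Osthus \cite{KO}, a bipartite $C_6$-free graph has a $C_4$-free subgraph with at least half of its edges. So every $C_6$-free graph has a subgraph of girth greater than $6$ with at least a quarter of its edges. Our graph $G$ has $O(n^{4/3})$ edges, by \eqref{eq:supersat}. Given $\eps\in(0,1/2)$, we can therefore extract $O(\log(1/\eps))$ edge-disjoint subgraphs of girth greater than $6$ which cover all but $\eps n^{4/3}$ edges.

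If $G$ had $2\eps n^{4/3}$ edge-disjoint $\ell$-cycles for some odd $\ell\le L-2$, then half of them would lie in the union of these subgraphs. For large $n$, Proposition \ref{prop:girth} with $k=3$ would give $\gg_\eps n^{L/3}$ copies of $C_L$, a contradiction. It remains to delete a maximal edge-disjoint family of $\ell$-cycles for each odd $\ell\le L-2$.
\end{proof}

\end{document}
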